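\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{question}{Question}
\newtheorem*{claim}{Claim}
\newcommand{\e}{\varepsilon}

\title{Hamilton cycles in directed expanders and other joined digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A digraph is $m$-joined if it has an edge from $X$ to $Y$ whenever $X$ and $Y$ are disjoint sets of $m$ vertices. We show that, for some $\delta>0$ and every $m\leq\delta n$, an $m$-joined digraph on $n$ vertices is Hamiltonian if and only if every set of at most $10m$ vertices lies in the interior of a collection of disjoint directed paths. In particular, every directed $C$-expander is Hamiltonian when $C$ is a large constant. This extends the theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov to digraphs, and strengthens it for graphs.

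We also deduce that the threshold bias of the Maker--Breaker Hamiltonicity game on the complete digraph is $(1+o(1))n/\log n$. Frieze and Pegden had determined this bias up to a constant factor.
\end{abstract}

\section{Introduction}\label{intro}

How much expansion forces a directed graph to contain a Hamilton cycle? Call a digraph \emph{$m$-joined} if there is an edge from $X$ to $Y$ for all disjoint vertex sets $X$ and $Y$ of size $m$. A digraph on $n\geq 2$ vertices is a \emph{directed $C$-expander} if it is $\lceil n/2C\rceil$-joined and every set $X$ of fewer than $n/2C$ vertices has $|N^+(X)|,|N^-(X)|\geq C|X|$. Here $N^+(X)$ and $N^-(X)$ are the sets of out-neighbours and in-neighbours of $X$ which lie outside $X$. We use the same terms for graphs, by regarding each edge as a pair of opposite directed edges.

\begin{question}
Is there a constant $C$ such that every directed $C$-expander contains a directed Hamilton cycle?
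\end{question}

For graphs, the link between expansion and Hamiltonicity goes back to P\'osa~\cite{Posa}. A criterion of Hefetz, Krivelevich and Szab\'o~\cite{HKS} shows that $C$-expanders are Hamiltonian when $C$ has order $\log n/\log\log n$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved that a large constant $C$ is enough. More recently, Brada\v{c} and Janzer~\cite{BJ} and M\"uyesser~\cite{Muy} treated regular graphs with much weaker expansion and polylogarithmic degree.

The proofs in~\cite{HKS,DMMPS} depend on P\'osa rotation, which reverses part of a path and so cannot be used in a digraph. The earlier expansion criteria for sparse digraphs that we know of require a parameter which grows with $n$. For example, Montgomery~\cite{Mon14a} covered digraphs by paths when small sets expand by a factor $\log^5n$, and Ferber, Nenadov, Noever, Peter and \v{S}kori\'c~\cite{FNNPS} worked with pseudorandom digraphs of polylogarithmic degree. We answer the question in the following stronger form, which assumes neither regularity nor an upper bound on the degrees.

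\begin{theorem}\label{expander}
There is some $\delta>0$ for which the following holds whenever $1\leq m\leq\delta n$. If $D$ is an $m$-joined digraph on $n$ vertices in which $|N^+(X)|,|N^-(X)|\geq 3|X|$ for every set $X$ of fewer than $m$ vertices, then $D$ is Hamiltonian.

In particular, if $C$ is a sufficiently large constant, then every directed $C$-expander is Hamiltonian.
\end{theorem}

In fact, we can say exactly which joined digraphs are Hamiltonian. Call a vertex set $Z$ \emph{coverable} if there are vertex-disjoint directed paths such that each vertex of $Z$ is an interior vertex of one of them. In a Hamiltonian digraph every set of fewer than $n/2$ vertices is coverable, as we may delete from the cycle an edge with no end in that set. A small set which is not coverable turns out to be the only obstruction.

\begin{theorem}\label{local}
There is some $\delta>0$ for which the following holds whenever $1\leq m\leq\delta n$. An $m$-joined digraph on $n$ vertices is Hamiltonian if and only if each set of at most $10m$ of its vertices is coverable.
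\end{theorem}

Theorem~\ref{local} applies to graphs as well. There it shows that the large expansion factor required of small sets in~\cite{DMMPS} can be replaced by the factor $2$ from P\'osa's original argument.

\begin{theorem}\label{graphs}
There is some $\delta>0$ for which the following holds whenever $1\leq m\leq\delta n$. If $G$ is an $m$-joined graph on $n$ vertices in which $|N(X)|\geq2|X|$ for every set $X$ of fewer than $m$ vertices, then $G$ is Hamiltonian.
\end{theorem}

Our proof has features in common with Montgomery's embedding of combs in random graphs~\cite{Mon14b}. He sets aside \emph{connectors}, which are subgraphs with many different Hamilton paths. Each is handled as a single path whose route is chosen only once the rest of the graph has been covered and the pieces have been joined by matchings. We too set aside flexible subgraphs, which we also call connectors, and we adapt his method of gaining expansion by removing a largest non-expanding set.

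The connectors in~\cite{Mon14b} are built from rotations, while we use a different construction. Ours carry many paths at once, and offer many independent choices at the price of permuting these paths in a way we do not control. We obtain the choices by applying the Sauer--Shelah lemma to the perfect matchings of a cubic bipartite multigraph. Any such multigraph will do, and this is what allows a connector to be built with few vertices. Each connector halves the number of paths needed to cover what has come before, until only one path remains.

As an application, consider the game in which Maker and Breaker alternately claim one edge and $b$ edges, respectively, of the complete digraph on $n$ vertices. Maker wins if her edges contain a directed Hamilton cycle. Krivelevich~\cite{Kri} showed that the threshold bias of the undirected game is $(1+o(1))n/\log n$. Frieze and Pegden~\cite{FPe} showed that the threshold of the directed game has order $n/\log n$, leaving the constant open.

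\begin{theorem}\label{game}
Let $\e>0$ be fixed and let $n$ be sufficiently large. If $b\leq(1-\e)n/\log n$, then Maker wins the Hamiltonicity game on the complete digraph with $n$ vertices.
\end{theorem}

This is tight, as Breaker can prevent even strong connectivity when $b\geq(1+\e)n/\log n$~\cite{FPe}.

Section~\ref{tools} collects the tools we need. In Section~\ref{cover} we show how to cover the digraph by $100m$ paths with ends fixed in advance. Connectors are introduced and constructed in Section~\ref{connectors}. We prove Theorems~\ref{expander}, \ref{local} and~\ref{graphs} in Section~\ref{mainproof}, and Theorem~\ref{game} in Section~\ref{gameproof}.

\section{Preliminaries}\label{tools}

\subsection{Notation}
Digraphs have no loops or repeated edges, but may contain both $uv$ and $vu$. We write $|D|$ for the number of vertices of $D$. Paths and cycles are directed unless we say otherwise, and the \emph{length} of a path is its number of edges. An \emph{oriented path} may have its edges directed arbitrarily, and it is \emph{antidirected} if the directions alternate. A \emph{linear forest} is a union of vertex-disjoint paths. For disjoint sets $A$ and $B$ of the same size, an \emph{$A,B$-linkage} is a union of $|A|$ vertex-disjoint paths which start in $A$ and end in $B$. We use $\log$ for the logarithm to base $e$.

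Each vertex $v$ has two \emph{slots}, its out-slot $(v,+)$ and its in-slot $(v,-)$. An edge $uv$ \emph{fills} the slots $(u,+)$ and $(v,-)$. The \emph{neighbours} of $(v,+)$ are the out-neighbours of $v$, and the neighbours of $(v,-)$ are the in-neighbours of $v$. For a set $X$ of slots, $\Gamma(X)$ is the set of all vertices which are a neighbour of some slot in $X$.

Among any $2m$ slots there are $m$ with the same sign. Therefore, in an $m$-joined digraph on $n$ vertices,
\begin{equation}\label{large}
|\Gamma(X)|>n-2m\quad\text{for every set $X$ of at least $2m$ slots.}
\end{equation}

\subsection{Shattered sets}
A family $\mathcal F$ of sets \emph{shatters} a set $U$ if every subset of $U$ equals $F\cap U$ for some $F\in\mathcal F$. Apart from the standard theory of bipartite matchings, we quote only the following two results.

\begin{theorem}[Sauer~\cite{Sauer}, Shelah~\cite{Shelah}]\label{SS}
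A family of more than $\sum_{i<r}\binom{t}{i}$ subsets of a set of size $t$ shatters some set of size $r$.
\end{theorem}

\begin{theorem}[Voorhoeve~\cite{Voor}; see also Schrijver~\cite{Sch}]\label{VS}
A $3$-regular bipartite multigraph with $t$ vertices in each class has at least $(4/3)^t$ perfect matchings, where parallel edges are regarded as distinct.
\end{theorem}

\begin{corollary}\label{shatter}
The perfect matchings of a $3$-regular bipartite multigraph with $20r$ vertices in each class shatter some set of $r$ edges.
\end{corollary}
\begin{proof}
There are $60r$ edges, and $\sum_{i\leq r}\binom{60r}{i}\leq(60e)^r<200^r<(4/3)^{20r}$.
\end{proof}

\subsection{Coverable sets}
The next lemma will let us deduce Theorems~\ref{expander} and~\ref{graphs} from Theorem~\ref{local}.

\begin{lemma}\label{coverable}
A vertex set $Z$ is coverable in each of the following cases.
\begin{enumerate}
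\item It lies in a digraph, and $|N^+(Y)|,|N^-(Y)|\geq3|Y|$ for every $Y\subset Z$.
\item It lies in a graph, and $|N(Y)|\geq2|Y|$ for every $Y\subset Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case, Hall's theorem gives pairwise disjoint sets $C^+(z)\subset N^+(z)\cup\{z\}$, $z\in Z$, of size $4$. Likewise, there are pairwise disjoint sets $C^-(z)\subset N^-(z)\cup\{z\}$ of size $4$. If $Y\subset Z$ is non-empty, then at most $|Y|/3$ vertices $y\in Y$ have $|C^+(y)\cap Y|\geq3$, and the same holds for $C^-$. Thus, for some $y\in Y$, both $C^+(y)$ and $C^-(y)$ have at least two vertices outside $Y$. Removing such vertices one at a time, we can list $Z$ as $z_1,\ldots,z_t$ so that $C^+(z_i)$ and $C^-(z_i)$ each have at least two vertices outside $\{z_1,\ldots,z_i\}$.

We build a linear forest by treating $z_1,\ldots,z_t$ in turn. If $z_i$ has no out-edge yet, add an edge $z_ic$, where $c\in C^+(z_i)\setminus\{z_1,\ldots,z_i\}$ is not the first vertex of the path containing $z_i$. The vertex $c$ had no in-edge, since it has not been treated and lies in no other set $C^+(z)$. Hence we still have a linear forest. Then, if $z_i$ has no in-edge, add one in the same way using $C^-(z_i)$. At the end, every vertex of $Z$ is an interior vertex.

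In the second case, take pairwise disjoint sets $C(z)\subset N(z)\cup\{z\}$ of size $3$, and draw an arrow from $z$ to each vertex of $C(z)$. Each vertex receives at most one arrow, so the directed cycles of arrows, including loops, are vertex-disjoint. Deleting their arrows leaves a rooted forest in which each $z\in Z$ has at least two children. Working down from the roots, select edges from each $z\in Z$ to its children so that $z$ is in exactly two selected edges. The selected edges form the required paths.
\end{proof}

\subsection{Finding paths}\label{paths}
We find paths using the technique of Friedman and Pippenger~\cite{FPi} and Haxell~\cite{Hax}, in a form which allows vertices to be released again (see~\cite{FFP,Mon19,DKN}). The method is well known, but we prove the version we need.

Throughout this subsection, $D$ is an $m$-joined digraph on $n$ vertices, where $n$ is large and $m\leq n/200$. We fix disjoint vertex sets $T$ and $W$ with $|W|\geq3n/4$, consider only the slots of vertices in $T\cup W$, and assume that
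\begin{equation}\label{intoW}
|\Gamma(X)\cap W|\geq6|X|\quad\text{for every set $X$ of at most $2m$ such slots.}
\end{equation}

An \emph{assignment} is a set $U\subset W$ together with a choice, for each $u\in U$, of a slot which has $u$ as a neighbour. We call $u$ a \emph{child} of that slot, and write $c(\sigma)$ for the number of children of a slot $\sigma$. The assignment is \emph{good} if every set $X$ of at most $4m$ slots satisfies
\[
s(X):=|\Gamma(X)\cap(W\setminus U)|-\sum_{\sigma\in X}(6-c(\sigma))\geq0.
\]
If $|U|\leq n/2$ and $2m\leq|X|\leq4m$, then \eqref{large} gives $s(X)\geq n/4-26m>0$. Together with \eqref{intoW}, this shows that the empty assignment is good.

\begin{lemma}\label{child}
A good assignment remains good when any vertex is removed from $U$. Moreover, if $|U|\leq n/2$ and $c(\sigma)<6$, then $\sigma$ can be given a new child from $W\setminus U$ so that the assignment remains good.
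\end{lemma}
\begin{proof}
Removing a child of a slot $\tau$ leaves $s(X)$ unchanged if $\tau\in X$, and does not decrease it otherwise.

For the second statement, call $X$ \emph{tight} if $|X|\leq4m$ and $s(X)=0$. Tight sets have size less than $2m$. As $s$ is submodular, for tight sets $X$ and $Y$ we have
\[
0\leq s(X\cup Y)\leq s(X)+s(Y)-s(X\cap Y)\leq0.
\]
Hence the union $X^*$ of all the tight sets not containing $\sigma$ is tight. Since $s(X^*\cup\{\sigma\})\geq0$ and $c(\sigma)<6$, the slot $\sigma$ has a neighbour $u\in W\setminus(U\cup\Gamma(X^*))$. Make $u$ a child of $\sigma$. This changes $s(X)$ only if $\sigma\notin X$ and $u\in\Gamma(X)$. Such a set $X$ was not tight, and $s(X)$ falls by only $1$.
\end{proof}

\begin{defn}
A subdigraph $S\subset D$ with $T\subset V(S)\subset T\cup W$ is a \emph{frame} if there is a good assignment with $U=V(S)\setminus T$ in which $c(\sigma)\leq d_S(\sigma)+1$ for every slot $\sigma$. Here $d_S(\sigma)$ is the number of edges of $S$ which fill $\sigma$.
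\end{defn}

The digraph on $T$ with no edges is a frame. Let $\lambda(j)=2\lceil\log_2(n/j)\rceil+1$.

\begin{lemma}\label{extend}
Let $S$ be a frame with $|S|\leq n/4$.
\begin{enumerate}
\item We can add a new isolated vertex to $S$ so that it remains a frame.
\item Let $X,Y\subset V(S)$ be disjoint sets of size $j\geq1$ whose vertices have in-degree and out-degree at most $3$ in $S$. Let $P$ be an oriented path with length $l$, where $\lambda(j)\leq l\leq n/10$. Then we can add to $S$ a copy of $P$, with first vertex in $X$, last vertex in $Y$ and new interior vertices, so that it remains a frame.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, some slot has no children, as there are more than $|U|$ slots. Give it a child using Lemma~\ref{child}, and add this child to $S$ as an isolated vertex.

For the second part, write $l=h+h'+1$ with $h,h'\geq\lceil\log_2(n/j)\rceil\geq 1$. We grow a forest with levels $X_0,\ldots,X_h$, where $|X_i|=\lceil m/2^{h-i}\rceil$. As $|X_0|\leq j$, we may take $X_0\subset X$. Given $X_{i-1}$, consider the out-slots of its vertices if the $i$th edge of $P$ points forwards, and their in-slots otherwise. As $|X_i|\leq2|X_{i-1}|$, we can form $X_i$ by giving each of these slots at most two new children. Then grow levels $Y_0\subset Y,Y_1,\ldots,Y_{h'}$ in the same way, following $P$ from its other end. Lemma~\ref{child} applies at each step, because each slot used had at most $4$ children beforehand, and at most $4m+l\leq n/4$ vertices are added in total.

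The sets $X_h$ and $Y_{h'}$ are disjoint and have size $m$, so there is an edge between them in the direction required by the $(h+1)$th edge of $P$. This edge completes a copy of $P$. Remove from $U$ all the new vertices which are not on this copy. The assignment remains good, and each remaining new child is joined to its slot by an edge of the copy, so we have a frame.
\end{proof}

If we do not mind how two sets are paired up, then they can be linked by paths which are short on average.

\begin{corollary}\label{link}
Let $1\leq k\leq e^{-5}n$, and let $S$ be a frame with $|S|+4k\log(n/k)\leq n/4$. Let $X,Y\subset V(S)$ be disjoint sets of size $k$ whose vertices have in-degree and out-degree at most $3$ in $S$. Then we can extend $S$ to a frame by adding $k$ vertex-disjoint oriented paths from $X$ to $Y$ with new interior vertices, using at most $4k\log(n/k)$ new vertices. We may require either that every path is directed from $X$ to $Y$, or that every path is antidirected, has odd length at least $3$ and has its first edge directed out of $X$.
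\end{corollary}
\begin{proof}
For $j=k,k-1,\ldots,1$, apply Lemma~\ref{extend} with $l=\lambda(j)$ to the $j$ unused vertices of $X$ and the $j$ unused vertices of $Y$. As $k!\geq(k/e)^k$, the number of new vertices is at most
\[
\sum_{j=1}^k\big(2\log_2(n/j)+2\big)\leq k\big(2\log_2(en/k)+2\big)\leq4k\log(n/k).\qedhere
\]
\end{proof}

\section{Covering by paths with fixed ends}\label{cover}

We would like small sets to expand into each of several prescribed sets. With no control on the degrees, we do not try to get this from a random partition. Instead, as in~\cite[Lemma 3.1]{Mon14b}, we take largest sets which fail to expand. We cannot discard their vertices, so we fill the offending slots with the edges of a small linear forest.

\begin{lemma}\label{clean}
Let $D$ be an $m$-joined digraph in which every set of at most $10m$ vertices is coverable. Let $V_1,\ldots,V_5\subset V(D)$ each have size at least $50m$. Then there is a set $R$ with $|R|\leq20m$ and a linear forest $F\subset D[R]$ with the following property. If $X$ is a set of at most $2m$ slots, none of which is filled by $F$, then $|\Gamma(X)\cap(V_i\setminus R)|\geq6|X|$ for each $i\in[5]$.
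\end{lemma}
\begin{proof}
Given a set $\Lambda$ of slots, let $Z(\Lambda)$ be the set of vertices with a slot in $\Lambda$. Let $G(\Lambda)$ be the bipartite graph joining each slot in $\Lambda$ to its neighbours outside $Z(\Lambda)$.

Choose sets of slots $X_1,\ldots,X_5$, each of size less than $2m$, and a maximum matching $M$ of $G(\Lambda)$, where $\Lambda=\bigcup_iX_i$, so that the following holds. If $R$ consists of $Z(\Lambda)$ and the vertices of $D$ matched by $M$, then
\begin{equation}\label{bad}
|\Gamma(X_i)\cap(V_i\setminus R)|\leq6|X_i|\quad\text{for each }i\in[5].
\end{equation}
This is possible, as the sets may be empty. Subject to this, maximise $\sum_i|X_i|$. Note that $|Z(\Lambda)|\leq10m$ and $|R|\leq20m$.

Suppose that a set $X$ of at most $2m$ slots is disjoint from $\Lambda$ and has $|\Gamma(X)\cap(V_i\setminus R)|<6|X|$ for some $i$. Then $X$ is non-empty, and \eqref{bad} holds with $X_i\cup X$ in place of $X_i$. If $|X_i\cup X|\geq2m$, then \eqref{large} gives $|V_i|\leq 6\cdot4m+|R|+2m<50m$, which is false. So $|X_i\cup X|<2m$. Delete from $M$ the edges which end in $Z(\Lambda\cup X)$, and use augmenting paths to turn what remains into a maximum matching of $G(\Lambda\cup X)$. Augmenting keeps matched vertices matched, so the new set $R$ contains the old one, and \eqref{bad} still holds. This contradicts maximality. Hence it is enough to find a linear forest in $D[R]$ which fills every slot in $\Lambda$.

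Let $Z=Z(\Lambda)$. Let $\Sigma\subset\Lambda$ consist of the unmatched slots and the slots which can be reached from them by $M$-alternating paths in $G(\Lambda)$. As $M$ is a maximum matching, every vertex of $\Gamma(\Sigma)\setminus Z$ is matched to a slot in $\Sigma$. Thus $\Gamma(\Sigma)\subset R$, and the slots in $\Lambda\setminus\Sigma$ are matched to distinct vertices of $R\setminus(Z\cup\Gamma(\Sigma))$.

As $Z$ is coverable, some linear forest fills every slot in $\Sigma$. Keep only its edges which fill such a slot, and note that they lie within $Z\cup\Gamma(\Sigma)$. Fill each slot of $\Lambda\setminus\Sigma$ which is still unfilled, using its partner in $M$. Each of these edges attaches a new vertex at an unfilled slot, so the result is a linear forest $F\subset D[R]$, as required.
\end{proof}

\begin{lemma}\label{linkage}
Let $m\leq n/2000$, and let $D$ be an $m$-joined digraph on $n$ vertices in which every set of at most $10m$ vertices is coverable. Then there are disjoint sets $A,B,W\subset V(D)$, with $|A|=|B|=100m$ and $|W|\geq3n/4$, such that
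\begin{enumerate}
\item condition \eqref{intoW} holds with $T=A\cup B$, and
\item for every $U\subset W$, the digraph $D-U$ has a spanning $A,B$-linkage.
\end{enumerate}
\end{lemma}
\begin{proof}
Partition $V(D)$ into $V_0,\ldots,V_5$, with $|V_i|=50m$ for $0\leq i\leq4$. Apply Lemma~\ref{clean} to $V_1,\ldots,V_5$ to get $R$ and $F$, and let $V_i'=V_i\setminus R$. Using at most $20m$ vertices of $V_0'$ in total, enlarge $V_1'\cup V_2'$ and $V_3'\cup V_4'$ to disjoint sets $A$ and $B$, respectively, of size $100m$. Let $W=V_5'$, so that $|W|\geq n-270m\geq3n/4$. As $A$, $B$ and $W$ avoid $R$, the first property holds.

Let $U\subset W$. Take a spanning linear forest of $D-(A\cup B\cup U)$ which contains $F$ and has as few paths as possible, counting isolated vertices as paths. It has fewer than $2m$ paths. Otherwise, there would be an edge from the last vertices of $m$ of the paths to the first vertices of $m$ others, and this edge would merge two paths.

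The in-slots of the first vertices of these paths are not filled by $F$, so by Hall's theorem they have distinct neighbours in $V_1'$. Similarly, the out-slots of the last vertices have distinct neighbours in $V_3'$. Use these neighbours to extend the paths so that they run from $A$ to $B$.

Let $A^*\supset V_2'$ and $B^*\supset V_4'$ be the sets of unused vertices of $A$ and $B$, so that $|A^*|=|B^*|$. It remains to find a perfect matching directed from $A^*$ to $B^*$. If there is none, then there are sets $X\subset A^*$ and $Y\subset B^*$ with $|X|+|Y|>|A^*|$ and no edge from $X$ to $Y$. One of them has size less than $m$. If $|X|<m$, then $X$ has at least $|X|$ out-neighbours in $V_4'$, so $|Y|\leq|B^*|-|X|$, a contradiction. If $|Y|<m$, we get a contradiction in the same way using $V_2'$.
\end{proof}

\section{$(k,w)$-connectors}\label{connectors}

We have no control over which vertex of $A$ is linked to which vertex of $B$ in Lemma~\ref{linkage}. The following subdigraphs are designed to cope with every possibility.

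\begin{defn}
A \emph{$(k,w)$-connector} is a digraph $H$ with disjoint sets $H^-,H^+\subset V(H)$ of size $w$, and $k$ vertex-disjoint edges $b_1a_1,\ldots,b_ka_k$ avoiding $H^-\cup H^+$, such that the following holds for every $I\subset[k]$. If we delete $a_i$ and $b_i$ for each $i\notin I$, and replace $b_ia_i$ by its reverse $a_ib_i$ for each $i\in I$, then the resulting digraph has a spanning $H^-,H^+$-linkage which contains all the reversed edges.
\end{defn}

We call the edges $b_ia_i$ the \emph{sockets} of $H$, and $w$ its \emph{width}. The reversed edges need not belong to the host digraph, as they stand for paths which will be supplied later.

\subsection{Using connectors}
A $(k,w)$-connector turns any linkage of $k$ paths into a linkage of $w$ paths.

\begin{lemma}\label{absorb}
Let $H$ be a $(k,w)$-connector with sockets $b_ia_i$, $i\in[k]$, and let $A$ and $B$ be disjoint sets of $k$ vertices outside $H$. Let $P$ be an $A,B$-linkage, let $Q$ be a $B,\{b_1,\ldots,b_k\}$-linkage and let $Q'$ be an $\{a_1,\ldots,a_k\},A$-linkage. Suppose that the interiors of all these paths are disjoint from each other and from $A\cup B\cup V(H)$. Then $H\cup P\cup Q\cup Q'$ has a spanning $H^-,H^+$-linkage.
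\end{lemma}
\begin{proof}
Together with the sockets, $P\cup Q\cup Q'$ forms a collection of vertex-disjoint cycles, each of which contains a socket. Pick one socket from each cycle, and let $I$ be the set of their indices. Deleting the chosen sockets turns the cycles into paths $P_i$, $i\in I$, where $P_i$ runs from $a_i$ to $b_i$. These paths cover $P\cup Q\cup Q'$, including the vertices $a_j$ and $b_j$ with $j\notin I$. Take the linkage which the definition of a connector gives for $I$, and replace each reversed edge $a_ib_i$ by $P_i$.
\end{proof}

We therefore want connectors with more sockets than paths. Two operations, both immediate from the definition, will be useful.
\begin{itemize}
\item \emph{Padding.} Adding to a $(k,w)$-connector a disjoint path of positive length gives a $(k,w+1)$-connector.
\item \emph{Joining in series.} Let $H_1$ and $H_2$ be a $(k_1,w)$-connector and a $(k_2,w)$-connector which are disjoint. Adding any $H_1^+,H_2^-$-linkage with new interior vertices gives a $(k_1+k_2,w)$-connector $H$, with $H^-=H_1^-$ and $H^+=H_2^+$.
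\end{itemize}

\subsection{Constructing connectors}
Our main construction works for every cubic bipartite multigraph, so that it can be carried out with Corollary~\ref{link}.

\begin{lemma}\label{cubic}
Let $K$ be a $3$-regular bipartite multigraph with classes $X_0$ and $Y_0$ of size $20r$. Form $H$ by replacing each edge $xy$ of $K$, where $x\in X_0$, by an antidirected path from $x$ to $y$ which has odd length at least $3$, has new interior vertices, and has its first edge directed out of $x$. Then $H$ is an $(r,|H|/2-r)$-connector.
\end{lemma}
\begin{proof}
Every vertex of $H$ is a source or a sink. Write $P_e$ for the path replacing $e\in E(K)$, and number its edges starting from $X_0$. Given a perfect matching $M$ of $K$, take the odd-numbered edges of $P_e$ for each $e\in M$, and the even-numbered edges of $P_e$ for each $e\notin M$. This gives a perfect matching $M'$ of $H$, directed from the sources to the sinks. In particular, there are $|H|/2$ sources and $|H|/2$ sinks.

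By Corollary~\ref{shatter}, the perfect matchings of $K$ shatter some set $\{e_1,\ldots,e_r\}$. Let the first four vertices of $P_{e_i}$ be $x_i,a_i,b_i,y_i$, so that its first three edges are $x_ia_i$, $b_ia_i$ and $b_iy_i$. Take the edges $b_ia_i$ as the sockets. Let $H^-$ and $H^+$ be the sets of sources and sinks, respectively, which lie in no socket. Then $x_i\in H^-$ and $y_i\in H^+$ for each $i$.

Given $I\subset[r]$, choose $M$ so that $e_i\in M$ exactly when $i\in I$. If $i\notin I$, then $M'$ contains $b_ia_i$, and we delete this edge with its ends. If $i\in I$, then $M'$ contains $x_ia_i$ and $b_iy_i$, which with the reversed socket form a path $x_ia_ib_iy_i$. Every other edge of $M'$ goes from $H^-$ to $H^+$. These paths and edges form the required linkage.
\end{proof}

When few paths remain, we can afford to join prescribed pairs of vertices, and so can build connectors of width $1$. The next construction is a directed version of the comparators of Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP}. In series, these play the part of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy (see~\cite{Muy}).

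\begin{lemma}\label{narrow}
Let $p\geq3$ be odd. Take the antidirected cycle with vertices $a$, $b$ and $x_i,y_i$, $i\in\mathbb Z_p$, and with edges
\[
x_0a,\quad ba,\quad by_1,\quad x_iy_i\ \ (i\in\mathbb Z_p),\quad x_iy_{i+1}\ \ (i\neq0).
\]
For each $i\neq0$, add a path $Q_i$ from $y_i$ to $x_{i+1}$ with new interior vertices. The resulting digraph $H$ is a $(1,1)$-connector with socket $ba$, $H^-=\{x_1\}$ and $H^+=\{y_0\}$.
\end{lemma}
\begin{proof}
Temporarily add an edge $Q_0$ from $y_0$ to $x_1$. The edges $x_iy_i$ and the paths $Q_i$ lead from each $x_i$ to $x_{i+1}$, so they form one cycle through all the vertices except $a$ and $b$. On the other hand, the edges $x_iy_{i+1}$ with $i\neq0$, the path $x_0aby_1$ through the reversed socket, and the paths $Q_i$ lead from each $x_i$ to $x_{i+2}$. As $p$ is odd, they form one cycle through all the vertices. In each case, deleting $Q_0$ leaves the required path from $x_1$ to $y_0$.
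\end{proof}

We can now find connectors in the setting of Section~\ref{paths}.

\begin{lemma}\label{build}
Let $\eta>0$ be a sufficiently small constant and let $n$ be sufficiently large. Let $D$, $T$ and $W$ be as in Section~\ref{paths}, let $S$ be a frame with $|S|\leq n/5$, and let $1\leq k\leq\eta n$. Then we can extend $S$ to a frame by adding a $(k,w)$-connector $H$ which is disjoint from $S$, has in-degrees and out-degrees at most $3$, and satisfies the following.
\begin{enumerate}
\item If $k\geq\sqrt n$, then $w=\lfloor k/2\rfloor$ and $|H|\leq10^4k\log^2(n/k)$.
\item If $k<\sqrt n$, then $w=1$ and $|H|\leq n^{2/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both bounds on $|H|$ are less than $n/100$, so the size conditions in Lemma~\ref{extend} and Corollary~\ref{link} will hold throughout. No slot will be filled by more than three edges, so the degree conditions will hold as well.

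Suppose first that $k\geq\sqrt n$. Let $L=\log(n/k)$, which we may assume is at least $20$, and let $q=\lceil10^3L\rceil$. As $k/q$ is large, we can write $k=r_1+\cdots+r_q$ with $k/2q\leq r_i\leq1.1k/q$ for each $i$. Note that $\log(n/r_i)\leq L+\log(2q)\leq2L$.

For each $i\in[q]$, add two sets of $20r_i$ isolated vertices using Lemma~\ref{extend}. Link these two sets three times by antidirected paths using Corollary~\ref{link}. However the vertices are paired, the three pairings form a $3$-regular bipartite multigraph. By Lemma~\ref{cubic}, we get a connector $H_i$ with $r_i$ sockets, where
\[
|H_i|\leq40r_i+240r_i\log(n/r_i)\leq500r_iL\leq0.55k.
\]
The width of $H_i$ is less than $|H_i|/2$, and so less than $w=\lfloor k/2\rfloor$. Pad $H_i$ to width $w$, by adding two equally large sets of isolated vertices and linking them by directed paths. Finally, use Corollary~\ref{link} to join $H_1,\ldots,H_q$ in series. This gives a $(k,w)$-connector $H$.

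Each linkage used for padding or joining has at most $k$ paths. As $x\log(n/x)$ is increasing for $x\leq n/e$, each has at most $4kL$ interior vertices. Therefore,
\[
|H|\leq q(0.55k+k+8kL)\leq10^4kL^2.
\]

Suppose now that $k<\sqrt n$, and let $p=\lambda(1)$, which is odd. We add a copy of the connector in Lemma~\ref{narrow} using Lemma~\ref{extend} with $j=1$. First add two isolated vertices, to serve as opposite vertices of the antidirected cycle. Then add the two oriented paths of length $p+1$ between them, and then the paths $Q_i$, each with length $p$. This uses $O(\log^2n)$ vertices. Adding $k$ such connectors and joining them in series gives a $(k,1)$-connector with $O(k\log^2n)\leq n^{2/3}$ vertices.
\end{proof}

\section{Proof of Theorems \ref{expander}, \ref{local} and \ref{graphs}}\label{mainproof}

We build a sequence of connectors of decreasing width, cover the remaining vertices with Lemma~\ref{linkage}, and only then choose the routes through the connectors.

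\begin{proof}[Proof of Theorem~\ref{local}]
Let $\delta>0$ be sufficiently small. As $n\geq m/\delta\geq1/\delta$, we may assume that $n$ is large. We saw in Section~\ref{intro} that the condition is necessary. Suppose, then, that $D$ is an $m$-joined digraph on $n$ vertices in which every set of at most $10m$ vertices is coverable. Take $A$, $B$ and $W$ from Lemma~\ref{linkage}. Let $T=A\cup B$, and let $S_0$ be the frame on $T$ with no edges. Set $A_0=A$, $B_0=B$ and $k_0=100m$.

Suppose we have a frame $S_i$ containing disjoint sets $A_i$ and $B_i$ of size $k_i>1$. Use Lemma~\ref{build} to add a $(k_i,k_{i+1})$-connector $H_i$, where $k_{i+1}=\lfloor k_i/2\rfloor$ if $k_i\geq\sqrt n$, and $k_{i+1}=1$ otherwise. Then use Corollary~\ref{link} to add a linkage $Q_i$ from $B_i$ to the tails of the sockets of $H_i$, and a linkage $Q_i'$ from the heads of these sockets to $A_i$. Call the resulting frame $S_{i+1}$, and let $A_{i+1}=H_i^-$ and $B_{i+1}=H_i^+$. Stop at the first $t$ with $k_t=1$. Finally, add a path $P^*$ from the vertex in $B_t$ to the vertex in $A_t$, to get a frame $S$.

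To see that these steps are possible, note that the ends of the added paths use slots which were unfilled, so all in-degrees and out-degrees remain at most $3$. For the sizes, let $f(x)=x\log^2(n/x)$. For $x\leq100\delta n$, this function is increasing and satisfies $f(x/2)\leq2f(x)/3$. The number of vertices used is therefore at most
\[
200m+3(10^4+8)f(100m)+n^{2/3}+8\sqrt n\log n+\lambda(1),
\]
which is less than $n/5$ when $\delta$ is small. Thus the size conditions hold at every step.

Let $U=V(S)\cap W$. By Lemma~\ref{linkage}, the digraph $D-U$ has a spanning $A_0,B_0$-linkage $P_0$. For $i=0,\ldots,t-1$ in turn, apply Lemma~\ref{absorb} to $H_i$, $P_i$, $Q_i$ and $Q_i'$. This gives an $A_{i+1},B_{i+1}$-linkage $P_{i+1}$ with vertex set $V(P_0)\cup V(S_{i+1})$. The last linkage $P_t$ is a single path, from the vertex in $A_t$ to the vertex in $B_t$, and it misses exactly the interior vertices of $P^*$. Hence $P_t\cup P^*$ is a Hamilton cycle of $D$.
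\end{proof}

\begin{proof}[Proof of Theorems~\ref{expander} and~\ref{graphs}]
Take $\delta\leq1/50$ for which Theorem~\ref{local} holds. In an $m$-joined digraph, every set $Y$ with $m\leq|Y|\leq10m$ has $|N^+(Y)|,|N^-(Y)|\geq n-11m\geq3|Y|$. So, in both theorems, the expansion condition holds for all sets of at most $10m$ vertices. By Lemma~\ref{coverable} all such sets are coverable, and Theorem~\ref{local} gives a Hamilton cycle.

Finally, let $C\geq1/\delta$, let $D$ be a directed $C$-expander on $n$ vertices, and let $m=\lceil n/2C\rceil$. If $m=1$, then $D$ is a complete digraph. Otherwise $m\leq n/C\leq\delta n$, and the first part of Theorem~\ref{expander} applies.
\end{proof}

\section{Proof of Theorem \ref{game}}\label{gameproof}

By Theorem~\ref{expander}, Maker need only build an expander. She does this with the minimum degree strategy of Gebauer and Szab\'o~\cite{GS}, randomised as by Krivelevich~\cite{Kri}. A strategy of this kind was used for digraphs in~\cite{FPe}. We include the analysis for completeness.

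\begin{proof}[Proof of Theorem~\ref{game}]
We may assume that $\e<1$, that Breaker moves first, and that he claims at most $b=\lfloor(1-\e)n/\log n\rfloor$ edges in each turn. With $\delta$ from Theorem~\ref{expander}, let $\mu=\min\{\delta,(\e/8)^2\}$, $m=\lfloor\mu n\rfloor$ and $K=\lceil12/\mu^2\rceil$.

In each of her first $2Kn$ moves, Maker \emph{serves} one of the $2n$ slots. A slot is \emph{active} if it has been served fewer than $K$ times. Its \emph{danger} is the number of Breaker's edges which fill it, minus $2b$ times the number of times it has been served. Maker serves an active slot of greatest danger by choosing uniformly at random an edge which fills it and does not belong to Breaker. She claims this edge, or any free edge if she owns it already. Only $o(n^2)$ edges are claimed in these rounds.

\begin{claim}
Whenever Maker serves a slot, she has at least $\e n/2$ edges to choose from.
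\end{claim}
\begin{proof}[Proof of the claim]
Let $\sigma_j$ be the slot served in move $j$, and fix a move $g$. For $j\leq g$, let $I_j=\{\sigma_j,\ldots,\sigma_g\}$, and let $\alpha_j$ be the average danger of the slots in $I_j$ just before move $j$. These slots are all active at that time, so $\sigma_j$ has the greatest danger among them.

Let $j<g$. If $I_{j+1}=I_j$, then Maker's move lowers the total danger of this set by $2b$, and Breaker's reply raises it by at most $2b$. Thus $\alpha_{j+1}\leq\alpha_j$. Otherwise $I_{j+1}=I_j\setminus\{\sigma_j\}$. In this case let $s=|I_{j+1}|$, and let $f_s\leq b$ be the number of edges in Breaker's reply which fill two slots of $I_{j+1}$. Removing $\sigma_j$ does not raise the average danger, so $\alpha_{j+1}\leq\alpha_j+(b+f_s)/s$.

Each value $s<2n$ occurs at most once, and we set $f_s=0$ if it does not occur. As the sets $I_j$ are nested, $f_1+\cdots+f_s\leq s^2/4$. Grouping the terms with $2^i\leq s<2^{i+1}$ gives $\sum_{s\leq b}f_s/s\leq2b$, while $\sum_{s>b}f_s/s\leq b\log(2n/b)$. Since $\alpha_1\leq b$, we have
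\[
\alpha_g\leq b+b(1+\log2n)+2b+b\log(2n/b)=(1-\e+o(1))n.
\]
At most $\alpha_g+2bK$ of the $n-1$ edges which fill $\sigma_g$ belong to Breaker, and the claim follows.
\end{proof}

Fix any strategy for Breaker, and let $D$ be Maker's digraph after $2Kn$ moves. Suppose that a set $X$ of size $x<m$ has $|N_D^+(X)|<3x$. Then all the $Kx$ edges chosen for its out-slots end in $X\cup Y$, for some set $Y$ of size $3x$. By the claim, each of them does so with conditional probability at most $8x/\e n\leq\sqrt{x/n}$. The same holds for in-slots. Hence the expansion condition of Theorem~\ref{expander} fails with probability at most
\[
2\sum_{1\leq x<m}\left(\Big(\frac{en}{x}\Big)^4\Big(\frac xn\Big)^{K/2}\right)^x\leq2\sum_{1\leq x<m}\Big(\frac xn\Big)^x=o(1).
\]

Now let $X$ and $Y$ be disjoint sets of size $m$. As Breaker claims $o(n^2)$ edges, only $o(n)$ slots are ever filled by more than $m/2$ of his edges. So at least $Km/2$ of Maker's moves serve an out-slot of $X$ which is filled at the time by at most $m/2$ of Breaker's edges. Each such move chooses an edge into $Y$ with conditional probability at least $m/2n$. Thus $D$ has no edge from $X$ to $Y$ with probability at most $\exp(-Km^2/4n)\leq e^{-2n}$. There are at most $4^n$ pairs $X,Y$, so $D$ is $m$-joined with probability $1-o(1)$.

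By Theorem~\ref{expander}, Maker wins with positive probability against every strategy of Breaker. Breaker therefore has no winning strategy. As the game is finite and has perfect information, Maker has one.
\end{proof}

\end{document}
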